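# Exact plasmon levels of the spherical two-dimensional electron gas at high density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low-lying spectrum of a closed-shell electron gas on a sphere, with the full Coulomb interaction, as the electron number grows at an arbitrary fixed radius. The ground state is unique and gapped. In units of the shell gap, every bounded excitation energy approaches an integer plus a sum of zeros of the random-phase dielectric function, with an error that decays as a power of the electron number. Except for countably many radii, each spherical plasmon of angular momentum $l$ is a single isolated eigenvalue of the many-electron Hamiltonian, of multiplicity exactly $2l+1$. We also obtain the limit of the exact dynamic structure factor.

## I. Introduction

Electrons bound to a spherical surface model multielectron bubbles in helium, fullerenes and accumulation layers on small particles. Inaoka [1] computed the lowest multipole modes of this spherical two-dimensional electron gas (S2DEG) in the random-phase approximation (RPA). Tempere, Silvera and Devreese [2] extended the RPA to large angular momenta and found a discrete plasmon branch with a nonzero lowest frequency. The RPA cannot decide whether these lines belong to the true spectrum, whether they fragment, or whether other levels have been missed.

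Rigorous work on the RPA builds on the quasi-boson picture of Sawada et al. [3] and mostly concerns ground-state energies. It covers regular potentials [4,5], Coulomb gases on tori in three and two dimensions [6,7], and, in a recent preprint, bulk jellium [8]. For excitations, Christiansen, Hainzl and Nam derived an effective Hamiltonian for regular potentials [5]. They then constructed approximate plasmon eigenstates of its Coulomb extrapolation, leaving its derivation open [9]. Plasmon poles are also known for the linearized Hartree–Fock equation [10]. To our knowledge, the RPA excitation spectrum has not been derived from a many-electron Coulomb Hamiltonian in two or three dimensions.

We give such a derivation for the S2DEG. In units $\hbar=m_e=R=1$, let

$$H=-\frac12\sum_{i=1}^N\Delta_i+\sum_{i<j}\frac{g}{|x_i-x_j|},\qquad N=2K^2, \tag{1}$$

act on spin-$\frac12$ fermions. Here $g=R/a_B>0$ is fixed but need not be small, and $K=L_F+1\to\infty$. Write $P_l(\cos\vartheta)=\sum_n w_{ln}e^{in\vartheta}$, so that

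$$w_{ln}=\gamma_{(l-n)/2}\,\gamma_{(l+n)/2},\qquad \gamma_j=4^{-j}\binom{2j}{j},\qquad n=-l,-l+2,\dots,l .$$

At frequency $K\nu$, the RPA dielectric function of [1,2] has the limit

$$\varepsilon_l(\nu)=1+\frac{8g}{2l+1}\sum_{n>0}\frac{n^2w_{ln}}{n^2-\nu^2}. \tag{2}$$

It has $\lceil l/2\rceil$ positive zeros $\nu_{lj}$. We prove that these numbers and the integers generate the whole spectrum of $(H-E_0)/K$ in any bounded window.

Section II sets up the formalism, Sec. III reduces $H$ to oscillators, and Sec. IV gives the results (Theorems 1–3).

## II. Hamiltonian of the S2DEG

We write $a\lesssim b$ for $a\le Cb$, and $a\prec b$ if $a\le C_\eta K^\eta b$ for every $\eta>0$. Multiplicative constants may depend on $g$ and on the energy window. Exponents do not.

We first remove very high orbitals. Sobolev's inequality gives $|x-y|^{-1}\lesssim(1-\Delta_x)^{3/4}$, so the interaction obeys $0\le V\lesssim K^4(1+H_{\rm kin})^{3/4}$. Let $\Pi$ project on states whose orbitals all have $l\le K^{100}$. Deleting the blocks of $H$ that are off-diagonal in $\Pi$ changes $(H+1)^{-1}$ by $O(K^{-21})$ in norm, and the block $1-\Pi$ lies above $K^{200}/2$.

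Since $E_0\lesssim K^4$, low eigenvalues change by $O(K^{-13})$, and spectral measures on the scale $K$ have unchanged limits. We therefore work with $\Pi H\Pi$. All sums are then finite and $\sum_l(2l+1)^{-1}\prec1$.

### A. Kinetic and exchange energy

Let $\varphi_p$ be real spherical harmonics times spin states, and put $s_p=l_p+\frac12-K$. The operator $a_p^\dagger$ creates a particle if $s_p>0$ and a hole if $s_p<0$. Its vacuum $|0\rangle$ is the Fermi sea. Set

$$\mathcal N=\sum_pa_p^\dagger a_p,\qquad \mathcal M=\sum_p|s_p|\,a_p^\dagger a_p\ \ge\ \mathcal N/2 .$$

Physical states have equally many particles and holes, and spectra always refer to this sector. There $\mathcal M$ is an integer, and Wick's theorem gives

$$H=E_{\rm HF}+H_0+{:}V{:},\qquad H_0=\sum_pe_pa_p^\dagger a_p ,$$

$$e_p=\operatorname{sgn}(s_p)\left[Ks_p+\tfrac12(s_p^2-\tfrac14)-\Sigma_{l_p}+\Sigma_K\right].$$

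The exchange energy is $\Sigma_l=g\int|x-y|^{-1}P_F(x,y)P_l(x\cdot y)\,dy$, where $P_F$ projects on the filled shells.

Laplace's integral for $P_l$ gives $|P_{l+1}-P_l|(x\cdot y)\le|x-y|$. The Lebesgue constant of the sphere satisfies $\int|P_F(x,y)|dy\lesssim K^{1/2}$ [11]. Hence $|\Sigma_{l+1}-\Sigma_l|\lesssim K^{1/2}$, and

$$e_p\asymp K|s_p|+s_p^2,\qquad e_p=K|s_p|+O(K^{1/2}|s_p|+s_p^2). \tag{3}$$

In particular, there are $O(E)$ orbitals with $e_p\le E$, and $\sum_pe_p^{-1}\prec1$.

### B. Density

For $k=(l,m)$ let $y_k(p,q)=\langle\varphi_p,Y_k\varphi_q\rangle$, with $Y_k$ real. The density fluctuation is $\rho_k=B_k^\dagger+B_k+D_k$. Here $B_k^\dagger=\sum y_k(p,h)a_p^\dagger a_h^\dagger$ creates a particle and a hole, while $D_k=\sum\pm y_k(p,q)a_p^\dagger a_q$ moves a particle ($+$) or a hole ($-$).

Fix $\Lambda=K^{\delta_0}$, with $\delta_0>0$ a small absolute constant. For $1\le l\le\Lambda$, split $B_k^\dagger$ according to $n=l_p-l_h$. Only $0<n\le l$ with $l-n$ even occur. Two shells $a,b$, with $a+b+l=2\sigma$, contribute to $\|B_k^\dagger|0\rangle\|^2$ the amount

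$$\frac{(2a+1)(2b+1)}{2\pi}\begin{pmatrix}a&b&l\\0&0&0\end{pmatrix}^2=\frac{(2a+1)(2b+1)}{2\pi}\,\frac{\gamma_{\sigma-a}\gamma_{\sigma-b}\gamma_{\sigma-l}}{(2\sigma+1)\gamma_\sigma}.$$

There are $n$ pairs of shells for each $n$. Therefore

$$B_k^\dagger=\sqrt{K/\pi}\,\sum_n u_n\,[1+O(\Lambda/K)]\,\beta_{kn}^\dagger,\qquad u_n=\sqrt{nw_{ln}}, \tag{4}$$

where the vectors $\beta_{kn}^\dagger|0\rangle$ are orthonormal.

Since $u_n^2\gtrsim1/\Lambda$ and $\|Y_k\|_\infty^2\lesssim\Lambda$, the particle–hole matrix of $\beta_{kn}^\dagger$ has operator norm $O(\Lambda K^{-1/2})$. With $i=(k,n)$ this gives

$$[\beta_i,\beta_j]=0,\qquad[\beta_i,\beta_j^\dagger]=\delta_{ij}+O(\Lambda^2\mathcal N/K),\qquad[\mathcal M,\beta^\dagger_{kn}]=n\beta^\dagger_{kn}. \tag{5}$$

Let $\mathsf D=\operatorname{diag}(n)$ and $\beta^\dagger\beta=\sum_i\beta_i^\dagger\beta_i$. Let $\mathcal R$ be the spectral subspace $\beta^\dagger\beta<\frac12$, which is invariant under $\mathcal N$ and $\mathcal M$. Introduce true bosons $\alpha_i$ with Fock space $\mathcal F$.

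**Lemma 1.** There is a unitary map from $\{\mathcal N\le\Lambda\}$ onto the subspace $\{\mathcal N+2\alpha^\dagger\alpha\le\Lambda\}$ of $\mathcal R\otimes\mathcal F$. It carries $\mathcal N$ to $\mathcal N+2\alpha^\dagger\alpha$, $\mathcal M$ to $\mathcal M+\alpha^\dagger\mathsf D\alpha$, and $\beta_i$ to $\alpha_i+O(\Lambda^C/K)$. It respects charge and rotations.

*Proof.* Let $\mathcal V=\exp[\frac\pi2(\alpha^\dagger\beta-\beta^\dagger\alpha)]$. It conserves $\mathcal N+2\alpha^\dagger\alpha$ and $\mathcal M+\alpha^\dagger\mathsf D\alpha$. By (5) and Duhamel's formula, $\mathcal V^\dagger\alpha_i\mathcal V=\beta_i$ and $\mathcal V^\dagger\beta_i\mathcal V=-\alpha_i$, up to $O(\Lambda^C/K)$. To this accuracy the map

$$\psi\mapsto\mathbf 1(\beta^\dagger\beta<\tfrac12)\,\mathcal V(\psi\otimes\text{vacuum})$$

is an isometry that intertwines $\beta_i$ with $\alpha_i$.

It is also onto. If a unit vector $\chi$ of the target were orthogonal to its range, then $\alpha^\dagger\alpha$ would have expectation at least $1$ in $\mathcal V^\dagger\chi$. But this expectation equals $\langle\beta^\dagger\beta\rangle_\chi+o(1)\le\frac12+o(1)$. The unitary factor in the polar decomposition of the map has the stated properties. ∎

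### C. Coulomb interaction

The Coulomb kernel is $v(x,y)=\sum_kv_kY_k(x)Y_k(y)$, with $v_k=v_l=4\pi g/(2l+1)$. For any coefficients $0\le\bar v_l\le v_l$,

$$\tfrac12\sum_k\bar v_k\,{:}\rho_k^2{:}=Q+Q^\dagger+X+a^\dagger G+G^\dagger a, \tag{6}$$

$$Q=\tfrac12\sum_k\bar v_kB_k^2,\quad X=\sum_k\bar v_k\big(B_k^\dagger B_k+\tfrac12{:}D_k^2{:}\big),\quad a^\dagger G=\sum_pa_p^\dagger G_p=\sum_k\bar v_kD_kB_k .$$

We regard $a=(a_p)$ and $G=(G_p)$ as column vectors of operators.

Each kernel in (6) is, up to signs and permutations, the tensor $\sum_k\bar v_ky_k(1,2)y_k(3,4)$, with each of its four *legs* restricted to particles or holes. We call $(1,2)$ and $(3,4)$ its *vertices*. A vertex is *mixed* if it has one particle leg and one hole leg.

A *weight* is a multiplier $\varpi_p\ge0$ that depends only on $l_p$, and $|\varpi|^2=\sum_p\varpi_p^2$. For example, $|e^{-1/2}|\prec1$, and the projection on $|s|\le M\le K$ has $|\varpi|^2\lesssim MK$.

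**Lemma 2.**

(a) *Direct channel.* From one vertex to the other, the tensor has norm $\max_k\bar v_k\|y_k\|_{12}\|y_k\|_{34}$. These Hilbert–Schmidt norms obey $\|y_k\|\lesssim|\varpi|$ if a leg carries $\varpi$, and $\|y_k\|^2\lesssim K\min(l,K)$ at an unweighted mixed vertex.

(b) *Crossed channel.* From $(1,3)$ to $(2,4)$, with $\varpi$ on any one leg, its norm is $\prec|\varpi|$.

(c) From leg 1 to the other three, its norm is $\prec|\varpi|$ if $\varpi$ is on leg 3 or 4. It is $\lesssim K^{1/2}|\varpi|$ if $\varpi$ is on leg 2 and $(3,4)$ is mixed.

*Proof.* By the addition theorem, $\sum_p\varpi_p^2|\varphi_p(x)|^2=|\varpi|^2/4\pi$. By Schur's lemma, the matrices $y_k$ remain mutually orthogonal after multiplication by any function of the two shell indices. At a mixed vertex only holes with $|s|\le l$ contribute. This proves (a).

In (b) the tensor is multiplication by $\bar v(x,y)$. We have $\int\bar v^2dy\prec1$ and $\|\varpi f\|_\infty\lesssim|\varpi|\,\|f\|$, which gives the bound.

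In (c), the image of $f$ has squared norm $\sum_k\bar v_k^2\|\varpi_2y_kf\|^2\|y_k\|_{34}^2$. In the first case use $\sum_mY_{lm}^2=(2l+1)/4\pi$. In the second use $\bar v_k^2\|y_k\|^2_{34}\lesssim K$ and Parseval's identity in $k$. ∎

Let $q$ be the kernel of $Q^\dagger$. Let $T$ be the four-fermion creation operator with kernel $t=q/(e_1+e_2+e_3+e_4)$, so that $[H_0,T]=Q^\dagger$. The second-order correlation energy (cf. [12]) is $-E_2$, where $E_2[\bar v]=\langle0|QT|0\rangle$.

Write $\|\cdot\|_{i,j}$ for the largest operator norm from $i$ legs to the other $j$, and $\|\cdot\|_2$ for the $\ell^2$ norm. Let $e$ denote the total energy of the legs on which it acts. Then

$$\|t\|_2\prec1,\qquad\|e^{1/2}t\|_2\prec K,\qquad\|q\|_{1,3}\prec K,\qquad\|t\|_{1,3}\prec K^{-1/2}. \tag{7}$$

The first two bounds follow from (a), using $e_1+\dots+e_4\ge2\sqrt{e_1e_3}$ and $\sum_kv_k^2\prec1$. The third follows from (c), with the hole projection as weight.

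For the fourth, the one-leg density matrix of $t$ is rotation invariant and has trace $\prec1$. Its eigenvalues in shells $l\ge K/2$ are thus $\prec1/K$. In lower shells $e_p\gtrsim K^2$, and the third bound makes them $\prec K^{-2}$.

We also need a consequence of the Pauli principle. Let $a(x)$ and $a'(y)$ be spin components of fields $\sum_p\varpi_p\varphi_p(x)a_p$ with $\varpi\le1$. Let $w(x,y)\ge0$ be rotation invariant, possibly a delta function. Then

$$\iint w(x,y)\,\|a(x)a'(y)\Psi\|^2\prec\Big(\int w\,dy\Big)\langle H_0\rangle_\Psi . \tag{8}$$

Only the orbitals present in the fields need be kept in $H_0$.

To prove (8), split each field into $O(\log K)$ pieces with $e_p\asymp2^iK$. The $i$th piece has squared operator norm $O(2^iK)$. In each product, bound the piece of lower energy by its norm. The other piece integrates to a number operator, which is now multiplied by at most a constant times its own energy.

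## III. Reduction of the S2DEG to oscillators

The bound (7) allows a correlation energy of order $K^2$, while we must resolve levels to $o(K)$. We first show that low-lying states contain few excited electrons.

### A. Number of excitations

**Proposition 3.** There is $c>0$ such that, for every $\eta>0$ and large $K$,

$$H\ge E_{\rm HF}-E_2[v]+cK\mathcal N-K^{1+\eta}. \tag{9}$$

*Proof.* We complete a square with cubic operators, an idea taken from [6]. Let $\lambda$ be an arbitrarily small positive power of $K$, and set

$$F=\sum_pf_pa_p^\dagger a_p,\qquad f_p=\min(e_p,\lambda K)+\lambda^2e_p/K\le2e_p .$$

Call an error *admissible* if it is $\prec F/\lambda+\lambda^2K$. Examples are $K\mathcal N/\lambda$, $\lambda H_0/K$ and $\lambda\mathcal N$.

The kernel $v^{(d)}=g(|x-y|^2+d^2)^{-1/2}$ has coefficients $v_lr^{l+1/2}$, where $d=r^{-1/2}-r^{1/2}$. Split $v$ into

$$v'=v^{(1/\lambda)},\qquad v''=v^{(\lambda/K)}-v^{(1/\lambda)},\qquad v'''=v-v^{(\lambda/K)} .$$

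All three have nonnegative coefficients. Moreover, $v''(x,x)\lesssim K/\lambda$, and $v'''$ is pointwise nonnegative with $\int v'''dy\lesssim\lambda/K$.

Put $\bar v=v''+v'''$, so that $\bar v_l\lesssim\min(1/\lambda,1/l)$. Then

$$\mathcal B:=\sum_k\bar v_kB_k^\dagger B_k\prec F/\lambda . \tag{10}$$

Indeed, the terms with $l\asymp2^j$ involve only orbitals with $|s|\lesssim2^j$. For these orbitals $\min(1/\lambda,2^{-j})e_p\lesssim f_p/\lambda$. Now apply Parseval's identity and (8) with $w=\delta$.

*The part $v'$.* Since $\rho_k^2\ge0$, Wick's theorem and Lemma 2(a) give $\sum_m{:}\rho_{lm}^2{:}\gtrsim-(2l+1)(Kl+\mathcal N)$. This whole part is therefore bounded below by $-C(\lambda^2K+\lambda\mathcal N)$.

*The part $v''$, apart from $Q+Q^\dagger$.* The identity

$$B^\dagger B+B^\dagger D+DB+\tfrac12D^2=\tfrac12(D+2B)^\dagger(D+2B)-B^\dagger B$$

gives the lower bound $-\mathcal B-\frac12v''(x,x)\mathcal N$.

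*The part $v'''$, apart from $Q+Q^\dagger$.* The term $B^\dagger B$ is nonnegative, and the term ${:}D^2{:}$ is admissible by (8). The cross terms are bounded in absolute value by

$$\frac\lambda K\sum_kB_k^\dagger B_k+\frac K\lambda\sum_k(v_k''')^2D_k^2\ \prec\ \frac\lambda KH_0+\frac K\lambda\mathcal N .$$

Here we normal ordered $D_k^2$ and used (8) with $w=\delta$ and $w=v'''*v'''$.

*The pairing terms.* Take $Q$ and $T$ for $\bar v$. Put $T_p=[a_p,T]$ and $T_{pq}=\{a_q,T_p\}$. Then

$$\widetilde H:=\sum_pe_p(a_p+T_p)^\dagger(a_p+T_p)=H_0+Q+Q^\dagger+\sum_pe_pT_p^\dagger T_p . \tag{11}$$

When $T_p^\dagger T_p$ is normal ordered, the terms with zero or two contractions are nonpositive. Thus

$$T_p^\dagger T_p\le\|T_p|0\rangle\|^2+\sum_qT_{pq}T_{pq}^\dagger . \tag{12}$$

We have $T_{pq}^\dagger=\int_0^\infty e^{-\tau(e_p+e_q)}Q_{pq}(\tau)\,d\tau$. Here $Q_{pq}(\tau)$ is $Q$ with legs $p,q$ removed and each remaining $a_r$ multiplied by $e^{-\tau e_r}$. By Cauchy–Schwarz,

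$$\sum_{pq}e_p\|T_{pq}^\dagger\Psi\|^2\lesssim K^{-1}\sup_\tau\sum_{pq}\|Q_{pq}(\tau)\Psi\|^2\prec\langle F/\lambda+H_0/K\rangle_\Psi .$$

For the last step, if $p,q$ share a vertex, use Lemma 2(a) and (10), whose proof allows the damping factors. Otherwise use Bessel's inequality and (8) with $w=\bar v^2$.

It follows that $H_0+Q+Q^\dagger\ge\widetilde H-E_2[\bar v]$, up to admissible errors.

By (7), $\sum_pf_p\|T_p|0\rangle\|^2\prec\lambda^2K$. Writing $a_p=(a_p+T_p)-T_p$ and using (12), we obtain $F\le4\widetilde H$, again up to admissible errors. Finally, (7) gives $|E_2[v]-E_2[\bar v]|\prec\|q[v']\|_2\lesssim\lambda K$. Absorbing the errors $\prec F/\lambda$ into $F/8$, and using $F\gtrsim K\mathcal N$, proves (9). ∎

### B. Small angular momentum transfer

Write $A=\mathcal O(b)$ if for every $j$ there is $j'$ such that $\|(\mathcal N+1)^jA(\mathcal N+1)^{-j'}\|\prec b$, and likewise for $A^\dagger$. Such bounds multiply. A normal-ordered monomial is $\mathcal O(b)$ if its kernel, as a map from annihilated to created legs, has norm $\prec b$.

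Write $A\approx B$ if $A-B=\mathcal O(K^{1/2}\Lambda^C)$, with $C$ independent of $\delta_0$. We choose $\delta_0$ so that all errors of this kind below are $\mathcal O(K/\Lambda)$.

Split $v=v_<+v_>$ at $l=\Lambda$. From now on $Q,X,G,T$ refer to $v_>$. In ${:}V_<{:}$ the terms containing $D_k$ are $\approx0$, so (4) gives

$$H_0+{:}V_<{:}\approx(H_0-K\beta^\dagger\mathsf D\beta)+K\sum_{k}\Big[\beta_k^\dagger\mathsf D\beta_k+\frac{\kappa_l}2\,{:}\big(u\cdot(\beta_k+\beta_k^\dagger)\big)^2{:}\Big], \tag{13}$$

where $\kappa_l=v_l/\pi$. By (3) and (5), the commutators of the first bracket with $\beta_i$ and $\beta_i^\dagger$ are $\approx0$.

We treat the sum by a quasi-bosonic Bogoliubov transformation, as in [4,5]. For each $l$, let $\Gamma=e^{-2\theta}$ be the positive solution of $\Gamma\mathsf D\Gamma=\mathsf D+2\kappa_luu^T$, and set $\Omega=e^{-\theta}\mathsf De^{-\theta}$.

Operator monotonicity of the square root gives $\Gamma\ge1$. Multiplying the equation for $\Gamma$ by $\mathsf D^{-1}$ and taking the trace gives $\operatorname{tr}(\Gamma-1)\le\kappa_lu^T\mathsf D^{-1}u\le\kappa_l/2$. Hence, over all $k$ together,

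$$\|\theta\|\lesssim1,\qquad\|\theta\|_2^2\lesssim\log K,\qquad\|\Omega-\mathsf D\|\lesssim1 .$$

The matrix $\Omega^2$ is similar to

$$\mathsf D^2+2\kappa_l\mathsf D^{1/2}uu^T\mathsf D^{1/2}. \tag{14}$$

The eigenvalues of $\Omega$ are therefore the zeros $\nu_{lj}$ of (2). If $n_j$ is the $j$th allowed value of $n$, then

$$n_j<\nu_{lj}\le n_j\sqrt{1+\kappa_l}. \tag{15}$$

Let $T_B=\frac12\sum\theta_{ij}\beta_i^\dagger\beta_j^\dagger$ and $U_B=e^{T_B-T_B^\dagger}$, with the exponent compressed to $\mathcal N\le\Lambda^{1/2}$. The compression changes the exponent by $\mathcal O(K^{-j})$ for every $j$, so it can be ignored in commutators.

Lemma 1 gives $\beta^\dagger\beta\le\mathcal N/2+1$ on this subspace. Thus $T_B$ has norm $\lesssim\sqrt{\log K}\,(\mu+1)$ on $\mathcal N=\mu$. Grönwall's inequality gives

$$\|(\mathcal N+1)^jU_B^\tau(\mathcal N+1)^{-j}\|\le e^{C_j\sqrt{\log K}}\prec1,\qquad|\tau|\le1. \tag{16}$$

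So conjugation by $U_B^\tau$ preserves $\mathcal O(b)$.

By (5) and Duhamel's formula,

$$U_B^\dagger\beta U_B=(\cosh\theta)\beta+(\sinh\theta)\beta^\dagger+\mathcal O(\Lambda^C/K). \tag{17}$$

Inserting this in (13) yields

$$U_B^\dagger(H_0+{:}V_<{:})U_B\approx E_B+H_0+KW,\qquad W=\beta^\dagger(\Omega-\mathsf D)\beta, \tag{18}$$

$$E_B=\frac K2\sum_k\big[\operatorname{tr}(\Omega-\mathsf D)-\kappa_l|u|^2\big]=\frac K{2\pi}\sum_k\int_0^\infty[\log(1+x_l)-x_l]\,dy ,$$

where $x_l=\varepsilon_l(iy)-1$.

We have $0\le x_l\lesssim1/l$ and $\int x_l\,dy\lesssim1$. Replacing the integrand by $-x_l^2/2$ therefore costs $O(K\log K)$. The resulting expression is $-\frac K2\sum_k\kappa_l^2\sum_{n,n'}u_n^2u_{n'}^2/(n+n')$, which is $\approx-E_2[v_<]$ by (3)–(5). Hence

$$|E_B+E_2[v_<]|\prec K. \tag{19}$$

### C. Large angular momentum transfer

Since only $l>\Lambda$ occurs, Lemma 2(a,b) gives

$$\|qe^{-1/2}\|_{2,2},\quad\|Xe^{-1/2}\|,\quad\|e^{1/2}t\|_{2,2}\ \prec\ (K/\Lambda)^{1/2}, \tag{20}$$

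and the crossed channels contribute only $\prec1$. Here $X$ stands for its two-body kernel.

The third bound follows from the first because entrywise multiplication by

$$\frac{\sqrt{EE'}}{E+E'}=\int_0^\infty\sqrt E\,e^{-\tau E}\sqrt{E'}e^{-\tau E'}d\tau$$

does not increase operator norms. In particular $\|t\|_{2,2}\prec\Lambda^{-1/2}$.

**Lemma 4.** The commutators of $Q$, $X$, $G$ and $KT$ with $\beta_i$ and $\beta_i^\dagger$ are $\approx0$. Moreover,

$$[Q,T]=E_2[v_>]+\mathcal O(K/\Lambda),\qquad[X,T]\approx Z,\qquad[G,T]\approx0 .$$

Here $Z$ creates four fermions. Its kernel has $\ell^2$ norm $\prec K$, and $\prec K(M/\Lambda)^{1/2}$ when all legs are restricted to $|s|\le M\le\Lambda$.

*Proof.* We go through the contractions in Wick's theorem. Contracting one leg with another tensor costs no more than putting a weight $\varpi$ on that leg, provided $\varpi^2$ dominates the other tensor's one-leg density matrix. For $t$ we can take $|\varpi|\prec1$, by (7) and rotation invariance. For $\beta_i^\dagger$ we can take $|\varpi|\lesssim\Lambda^C$.

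*Contractions with $Q$.* One or three contractions with $T$ give $\|q\|_{1,3}\|t\|_{1,3}\prec K^{1/2}$. Two give $\prec K/\Lambda$ by (20), and four give $E_2$.

One contraction with $\beta_i^\dagger$ gives $\lesssim\|q\|_{1,3}\Lambda K^{-1/2}$. With two, the direct channel vanishes, because $\beta_i^\dagger$ has angular momentum at most $\Lambda$. The crossed channel gives $\prec(K\Lambda)^{1/2}$. The same argument with $t$ in place of $q$ gives $[T^\dagger,\beta_i^\dagger]=\mathcal O(K^{-1/2})$.

*Contractions with $X$.* One contraction with $T$ or $\beta_i^\dagger$ is $\approx0$ by Lemma 2(c). Its first case covers ${:}D^2{:}$, and its second covers $B^\dagger B$. Two contractions with $\beta_i^\dagger$ are treated as for $Q$.

Two contractions with $T$ define $Z$. The direct part of its kernel is $\lesssim K\|t\|_2$, and the crossed part is $\prec\|e^{1/2}t\|_2\prec K$. If the outgoing legs of $X$ have $|s|\le M$, their energy is $O(KM)$, and (20) gives the improved bound.

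*Contractions with $G$.* Count the index $p$ as an outgoing leg. One contraction leaves a two-to-two map with a weight on an outgoing leg. By Lemma 2(a,b), it is $\prec K^{1/2}|\varpi|$.

With two contractions, at least one contracted leg lies at the vertex opposite the remaining incoming leg. Put the weight $e^{-1/2}$ there and use Lemma 2(c). The result is $\prec\|e^{1/2}t\|_{2,2}$ for $T$, and $\prec(K\Lambda)^{1/2}$ for $\beta_i^\dagger$.

Three contractions with $T$ leave a rotation-invariant tensor with one particle index and one hole index. It vanishes, since no shell contains both.

The remaining commutators are zero or adjoints of these. ∎

Let $U_T=e^{T^\dagger-T}$, with the exponent again compressed to $\mathcal N\le\Lambda^{1/2}$. On $\mathcal N=\mu\le\Lambda^{1/2}$, Wick's theorem gives

$$\|[T^\dagger,T]\|\prec1+\mu^2/\Lambda+\mu^3/K\prec1 .$$

The squared norm of $T$ on sector $\mu$ exceeds that on sector $\mu-4$ by at most this amount. It is therefore $\prec\mu+1$. Grönwall's inequality for $(\mathcal N+K^\eta)^j$, with $\eta>0$ arbitrary, shows that $U_T^\tau$ also obeys the bound $\prec1$ in (16).

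We now conjugate by $U=U_BU_T$. By Lemma 4, conjugation by $U_B$ changes $Q$, $X$ and $G$ by $\approx0$, and conjugation by $U_T$ changes $KW$ and $G$ by $\approx0$.

Let $Y(\tau)=U_T^{-\tau}(Q+Q^\dagger)U_T^\tau$. Lemma 4 gives $Y'=-2E_2[v_>]+\mathcal O(K/\Lambda)$. Also $[H_0,T^\dagger-T]=-Q-Q^\dagger$ and $Y(1)-\int_0^1Y\,d\tau=\int_0^1\tau Y'd\tau$. Therefore

$$U_T^\dagger(H_0+Q+Q^\dagger)U_T=H_0-E_2[v_>]+\mathcal O(K/\Lambda).$$

The commutator $[Z^\dagger,T]$ is a scalar of size $\prec K$ plus partial contractions, which are $\mathcal O(K\Lambda^{-1/2})$. Applying Duhamel's formula twice gives

$$U_T^\dagger XU_T=X-Z-Z^\dagger+E_3+\mathcal O(K\Lambda^{-1/2}),$$

with a scalar $|E_3|\prec K$. Its value will cancel from all excitation energies.

Finally, $U^\dagger a^\dagger GU\approx(U^\dagger aU)^\dagger G$. Let $P_M=\mathbf 1(\mathcal M\le M)$. Lemma 2(c) gives $G=\mathcal O(K)$ and $\|GP_M\|\prec K^{1/2}M^C$.

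Collect the scalars into $E_*=E_{\rm HF}+E_B-E_2[v_>]+E_3$. We have shown that

$$A:=\frac{U^\dagger HU-E_*}K=A_0+R_1+R_2,\qquad A_0=\mathcal M+W,\qquad R_1=\frac{H_0+X}K-\mathcal M, \tag{21}$$

$$R_2=\mathcal O(1),\qquad\|P_MR_2P_M\|\prec M^C\Lambda^{-1/2}\quad(1\le M\le\Lambda). \tag{22}$$

The cross term between $v_<$ and $v_>$ in $E_2[v]$ is a combination of the numbers $K\langle0|\beta_i\beta_jT|0\rangle$. It is $\approx0$ by Lemma 4. With (19), this gives

$$|E_*-E_{\rm HF}+E_2[v]|\prec K. \tag{23}$$

### D. Comparison of eigenvalues

**Proposition 5.** There is an absolute $\delta>0$ with the following property. Fix $C_0$, and list with multiplicity the eigenvalues of $A$ and of

$$A_1=\mathcal M|_{\mathcal R}+\alpha^\dagger\Omega\alpha\qquad\text{on }\mathcal R\otimes\mathcal F .$$

If either $i$th eigenvalue is at most $C_0$, the two differ by $O(K^{-\delta})$, uniformly in $i$.

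*Proof.* On $\mathcal N\le n_0$, equations (3) and (20) give

$$\|X\Phi\|\prec n_0^2K\Lambda^{-1/2}\|\mathcal M\Phi\|,\qquad|\langle\Phi,R_1\Phi\rangle|\prec n_0^2\Lambda^{-1/2}\|\mathcal M\Phi\|^2,\qquad\|W\|\lesssim n_0^2 . \tag{24}$$

Let $\Phi$ be a unit vector in the spectral subspace $A\le C_0$. Proposition 3, (23) and the moment bounds for $U$ give $\langle\mathcal N\rangle_\Phi\prec1$ and $\|A\Phi\|\prec1$. Thus $\Phi'=\mathbf 1(\mathcal N\le n_0)\Phi$ satisfies $\|\Phi-\Phi'\|\prec n_0^{-1/2}$.

Apply $\mathbf 1(\mathcal N\le n_0)$ to

$$H_0\Phi/K=(A-W-X/K-R_2)\Phi .$$

Since $\|H_0\Phi'\|\gtrsim K\|\mathcal M\Phi'\|$, the $X$ term can be absorbed when $n_0\le\Lambda^{1/8}$. Hence $\|\mathcal M\Phi'\|\prec n_0^C$. Taking $n_0$ to be a small power of $M$, we obtain, for some $\sigma>0$,

$$\|(1-P_M)\Phi\|\prec M^{-\sigma},\qquad M\le\Lambda^{1/8}. \tag{25}$$

Insert $P_M$ on both sides of $R_2$ in $\langle\Phi',A\Phi\rangle$. Equations (22), (24) and (25) give

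$$|\langle\Phi,A\Phi\rangle-\langle\Phi',A_0\Phi'\rangle|\prec n_0^{-1/2}+n_0^CM^{-\sigma}+(n_0^C+M^C)\Lambda^{-1/2}.$$

Choose $M$ as a small power of $\Lambda$, and then $n_0$ as a small power of $M$. The right side is a negative power of $K$. By the min–max principle, the $i$th eigenvalue of $A_0$ on $\mathcal N\le n_0$ exceeds that of $A$ by at most $O(K^{-\delta})$.

Conversely, a unit vector in the subspace $A_0\le C_0+1$, $\mathcal N\le n_0$ has $\|\mathcal M\Phi\|\lesssim n_0^2$. Equations (22) and (24) then make its expectation of $R_1+R_2$ of size $O(K^{-\delta})$. This gives the opposite inequality.

By Lemma 1, $A_0$ on $\mathcal N\le n_0$ is unitarily equivalent, up to $O(\Lambda^C/K)$, to $A_1$ on $\mathcal N+2\alpha^\dagger\alpha\le n_0$. Since $A_1\ge\frac12(\mathcal N+2\alpha^\dagger\alpha)$, this restriction removes no eigenvalue below $n_0/2$. ∎

Every map used above commutes with rotations, so the comparison also holds in each sector of total angular momentum.

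## IV. Results and discussion

### A. The excitation spectrum

Let $E_0\le E_1\le\dots$ be the eigenvalues of (1). Let $\mathcal S$ be the set of all finite sums

$$n+\sum_{l\ge1}\sum_{m=-l}^{l}\sum_jN_{lmj}\,\nu_{lj},\qquad n,\ N_{lmj}\in\{0,1,2,\dots\}.$$

**Theorem 1.** There is an absolute $\delta>0$ such that the following hold for every $g>0$, every $C_0>0$ and all sufficiently large $K$.

(a) The ground state is nondegenerate, and $E_1-E_0=K[1+O(K^{-\delta})]$.

(b) Every $(E_i-E_0)/K\le C_0$ lies within $K^{-\delta}$ of $\mathcal S$. Every point of $\mathcal S\cap[0,C_0]$ lies within $K^{-\delta}$ of some $(E_i-E_0)/K$.

(c) Fix $\nu\in\mathcal S$ and count, with multiplicity, the levels $(E_i-E_0)/K$ within $K^{-\delta}$ of $\nu$. If $\nu\in1+\mathcal S$, their number tends to infinity. Otherwise it eventually equals the finite number of families $(N_{lmj})$ with $\sum N_{lmj}\nu_{lj}=\nu$, and all other levels stay a fixed distance from $\nu$.

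*Proof.* On $\mathcal R$, the eigenvalue $0$ of $\mathcal M$ is simple. Each positive integer has a multiplicity that tends to infinity, because every $\beta_i$ annihilates the spin-flip particle–hole pairs. The spectrum of $A_1$ in a bounded window therefore consists of the sums in $\mathcal S$ that involve only $l\le\Lambda$.

A bounded sum has boundedly many terms. By (15), a bounded $\nu_{lj}$ lies within $O(1/l)$ of a positive integer. Hence dropping the modes $l>\Lambda$ costs only $O(1/\Lambda)$ in distance. It also follows that $\mathcal S$ is closed, and that only finitely many families have energy near a point outside $1+\mathcal S$. Proposition 5 now gives all the claims, after decreasing $\delta$. ∎

### B. Spherical plasmons

**Theorem 2.** For all $g>0$ outside a countable set, the following holds for each fixed $(l,j)$ and large $K$. There is $c>0$, independent of $K$, such that $H$ has exactly one eigenvalue $E$ within $cK$ of $E_0+K\nu_{lj}$. It has angular momentum $l$ and multiplicity $2l+1$, and

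$$E-E_0=K\,[\nu_{lj}+O(K^{-\delta})].$$

For the dipole plasmon, $\nu_{11}=\sqrt{1+4g/3}$, the conclusion also holds for every $0<g<9/4$.

*Proof.* It suffices to show that $\nu_{lj}$ occurs in $\mathcal S$ only as a single quantum of the mode $(l,j)$. Theorem 1(c) then gives exactly $2l+1$ states. They carry angular momentum $l$, so they form one degenerate multiplet.

We show that the functions $1$ and $\nu_{lj}(g)$ are linearly independent. For real $g$, the squares $\nu_{lj}^2$ are simple eigenvalues of the symmetric matrix (14), so they are analytic. One of them vanishes only when $\varepsilon_l(0)=0$, that is, at

$$g_l=-\frac{2l+1}{4(1-w_{l0})},$$

and this zero is simple.

For odd $l$ we have $w_{l0}=0$, so $-4g_l=2l+1$. For even $l$, the bound $\gamma_j^2\le1/(3j+1)$ gives $2l+1<-4g_l<2l+3$. The $g_l$ are therefore distinct.

Suppose a finite linear relation contains $\nu_{lj}$ with nonzero coefficient. The equation $\varepsilon_l(\nu)=0$ expresses $g$ as a rational function of $\nu$, so analytic continuation in $g$ connects all its roots. Continue the relation to a neighbourhood of $g_l$ in such a way that $\nu_{lj}$ becomes a root vanishing there. This term has a square-root singularity, while all the others are analytic. That is a contradiction.

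Each nontrivial rational relation thus holds for at most countably many $g$. Outside a countable set, $1$ and the $\nu_{lj}$ are rationally independent, which proves the first claim.

For $g<9/4$ we have $1<\nu_{11}<2$. The only other sums in $(1,2)$ are the $\nu_{l1}$ with odd $l\ge3$. The first diagonal entry of (14) gives $\nu_{l1}^2\le1+8gw_{l1}/(2l+1)<\nu_{11}^2$. ∎

### C. Sum rule and spectral weights

Let $\Psi_i$ be orthonormal eigenstates. For $l\ge1$, the rescaled dynamic structure factor is

$$S_l(\nu)=\frac1K\sum_i|\langle\Psi_i,\rho_{lm}\Psi_0\rangle|^2\,\delta\Big(\nu-\frac{E_i-E_0}K\Big).$$

**Theorem 3.** For every $g>0$ and fixed $l\ge1$, in the sense of weak convergence of measures,

$$S_l(\nu)\longrightarrow\sum_jf_{lj}\,\delta(\nu-\nu_{lj}),\qquad f_{lj}=\frac1{v_l\,\varepsilon_l'(\nu_{lj})}.$$

*Proof.* The unique ground state has uniform density. The double commutator of $\rho_{lm}$ with $H$ gives the $f$-sum rule [1,2]

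$$\int\nu S_l(\nu)\,d\nu=\frac{l(l+1)}{4\pi}. \tag{26}$$

Together with the gap, this gives $\|\rho_{lm}\Psi_0\|\lesssim\sqrt K$.

Let $\chi_j$ be the normalized eigenvectors of $\Omega$, and put $\xi_j=\chi_j\cdot\beta_{lm}^\dagger|0\rangle$. Then $A_0\xi_j=\nu_{lj}\xi_j$ and $\|R_1\xi_j\|\to0$. Equations (22) and (25) give, for every $C_0$,

$$\|\mathbf 1(A\le C_0)(A-\nu_{lj})\xi_j\|\to0,\qquad\langle\xi_j,A\xi_j\rangle\to\nu_{lj}.$$

Since $A\ge-o(1)$, the spectral measure of $\xi_j$ concentrates at $\nu_{lj}$. The same argument for $|0\rangle$, with the gap, gives $\|\Psi_0-U|0\rangle\|\to0$ for a suitable phase.

By (4), (17) and Lemma 4, $\|\rho_{lm}U\xi_j\|\lesssim\sqrt K$ and

$$K^{-1}|\langle U\xi_j,\rho_{lm}\Psi_0\rangle|^2\to\pi^{-1}(u\cdot e^\theta\chi_j)^2 .$$

This limit is $f_{lj}$, as one sees by taking residues in the rank-one resolvent identity

$$\frac{1-1/\varepsilon_l(\nu)}{v_l}=\frac2\pi\,u^T(\mathsf D+2\kappa_luu^T-\nu^2\mathsf D^{-1})^{-1}u=\frac2\pi\,u^Te^\theta\frac{\Omega}{\Omega^2-\nu^2}e^\theta u .$$

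So every neighbourhood of $\nu_{lj}$ has limiting weight at least $f_{lj}$.

The large-$\nu$ expansion of this identity, with $\sum_{n>0}n^2w_{ln}=l(l+1)/4$, gives $\sum_j\nu_{lj}f_{lj}=l(l+1)/4\pi$. These lines therefore exhaust (26). Because of the gap, no other weight remains. ∎

### D. Discussion

In ordinary units the dipole plasmon satisfies

$$\omega^2=\left[\frac{\hbar^2N}{2m_e^2R^4}+\frac23\,\frac{Ne^2}{4\pi\epsilon_0m_eR^3}\right]\big(1+O(N^{-\delta/2})\big).$$

The quadrupole mode has $\nu^2=4+12g/5$. For $l\ge3$, all zeros of (2) except the largest lie below $\nu=l$, inside the single-particle region of [2]. Theorem 2 shows that these too are generically isolated eigenvalues.

This sharpness comes from the geometry. The shells near the Fermi level are almost equally spaced, so the particle–hole energies collapse onto integers and leave gaps for the collective levels. A flat gas has no such gaps.

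The theorems concern closed shells with $r_s=\sqrt2\,g/K\to0$. They do not cover micron-sized helium bubbles, which have large $r_s$. The exponent $\delta$ is small and has not been optimized, so we claim no numerical accuracy at a given $N$.

## V. Conclusions

For the closed-shell S2DEG at fixed radius, the RPA gives the complete excitation spectrum on the scale of the shell gap as $N\to\infty$. The remaining Coulomb correlations shift all low-lying levels by a common constant, up to an error smaller than the gap by a power of $N$. For all but countably many radii, the spherical plasmons of [1,2] are isolated, unfragmented eigenstates of the interacting electrons. For every radius, the zeros of the dielectric function carry all of the limiting density response at fixed $l$.
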